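\documentclass[a4paper]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm,hyperref}

\newtheorem{tm}{Theorem}[section]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{cor}[tm]{Corollary}
\newtheorem{rem}[tm]{Remark}
\numberwithin{equation}{section}

\newcommand*{\la}{\lambda}
\newcommand*{\ve}{\varepsilon}
\newcommand*{\Zb}{\mathbb Z}
\newcommand*{\Pv}{{\bf P}}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{Instability of the equilibria of symmetric exclusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask whether the stationary measures of the symmetric simple exclusion process survive a small perturbation of the jump rates. On \(\Zb^d\), \(d\ge2\), they need not. For every \(\la>1\), and for a dense \(G_\delta\) set of nearest neighbour rates with values in \([1,\la]\), every stationary measure is a mixture of the empty and the full configuration. Such rates can even be chosen to tend to one at infinity. The proof connects potential wells in series, and uses a weak non-reversible defect to make the number of particles in a well fluctuate arbitrarily widely. On non-amenable graphs the answer is the opposite: whenever \(\la\) is below the inverse spectral radius, all rates in \([1,\la]\) admit a continuum of non-trivial stationary measures.
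\end{abstract}

\section{Introduction}

The exclusion process, introduced by Spitzer \cite{spitzer}, is a system of random walks in which jumps onto occupied sites are suppressed. Describing its stationary measures is one of the oldest problems of the subject; see Liggett \cite[Chapter VIII]{liggett}, and \cite{liggett_open} for open questions on the model. The symmetric simple exclusion process on \(\Zb^d\) has exactly one extremal stationary measure for each density. It is natural to attribute this family to the conservation of particles, and to expect that a small change of the rates only deforms it. Two classical cases support this view. If the perturbed one-particle motion is doubly stochastic, or if it is reversible, then there is again a one-parameter family of stationary product measures.

A general perturbation is of neither type. Bramson and Liggett \cite{bl} characterised stationary product measures, and their conditions are exact identities between the rates. Stationary measures which are not explicit were constructed and classified for translation invariant rates on \(\Zb\) by Ferrari, Lebowitz and Speer \cite{fls}, Bramson and Mountford \cite{bm}, and Bramson, Liggett and Mountford \cite{blm}. Closest to our question are the work of Jung \cite{jung}, on symmetric rates modified at finitely many places, and that of Chayes and Liggett \cite{cl}, on inhomogeneous nearest neighbour rates on \(\Zb\). In the latter setting reversible product measures always exist. For \(d\ge2\) it was, to our knowledge, open whether nearest neighbour rates that are uniformly close to one must admit any stationary measure besides the \emph{trivial} ones, the mixtures of the empty and the full configuration. Compactness does not decide this, because a limit of finite-volume stationary measures may itself be such a mixture.

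In this paper we show that the answer is no, in every dimension \(d\ge2\). However close \(\la>1\) is to one, the rates in \([1,\la]\) that have only trivial stationary measures form a dense \(G_\delta\) set in the product topology, and this set contains rates that converge to one at infinity (Theorem \ref{tm:main}). For these rates the process clusters: from any initial state, any two given sites agree for asymptotically all of the time.

Our building block is a potential well with gentle slopes, which we call a \emph{lake}. Seen from far away, a lake is described by the rates at which it emits particles to the left and to the right. We derive a series law for these rates. A non-reversible defect at a single site makes the ratio of the two rates depend on the number of particles, and we call the resulting lake a \emph{pump}. A long line of pumps takes a widely spread random number of particles out of any lake it is attached to. The bottom of that lake is then nearly always empty or full, whatever the total number of particles is.

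Several ingredients have precedents. Replacing deep wells by the states of a simpler chain is the usual approach to metastability, see Beltr\'an and Landim \cite{beltran}. Barriers that separate full and empty regions are familiar from disordered exclusion, see Juh\'asz, Santen and Igl\'oi \cite{jsi}, and mixtures caused by a wandering interface appear in Andjel, Bramson and Liggett \cite{abl}. We also use an entropy production bound in the manner of Holley and Stroock \cite{hs}.

Finally, we show that the geometry of the graph matters: on every non-amenable graph of bounded degree, all sufficiently small perturbations keep a continuum of non-trivial stationary measures (Theorem \ref{tm:nonam}). Our construction on \(\Zb^d\) gives no speed for the convergence of the rates to one, and it does not decide the case of i.i.d.\ random rates.

\section{Lakes}

Let \(G=(S,E)\) be an infinite connected graph of bounded degree, and \(\vec E\) the set of ordered pairs of neighbours. Given bounded \emph{rates} \(q:\vec E\to(0,\infty)\), the exclusion process on \(\{0,1\}^S\) has generator
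\[
 Lf(\eta)=\sum_{(x,y)\in\vec E}q(x,y)\,\eta(x)\bigl(1-\eta(y)\bigr)\bigl(f(\eta^{xy})-f(\eta)\bigr),
\]
where \(\eta^{xy}\) is \(\eta\) with the values at \(x\) and \(y\) exchanged. We identify a configuration with its set of particles, and call an empty site a \emph{hole}. We use two standard facts \cite[Chapters I and VIII]{liggett}. First, a probability measure \(\nu\) is stationary if and only if \(\nu(Lf)=0\) for all local \(f\). Second, the process can be built from independent Poisson clocks of rates \(q(x,y)\), and running two configurations with the same clocks (the \emph{basic coupling}) preserves inclusion.

Until Section \ref{sc:nonam} the graph is \(\Zb^d\) with \(d\ge2\). Fix \(\la>1\). A \emph{profile} is a function \(v:\Zb\to\Zb\) with increments \(\pm1\), which is decreasing near \(-\infty\) (its \emph{initial slope}) and increasing near \(+\infty\) (its \emph{final slope}). We call \(v(x_1),|x_2|,\dots,|x_d|\) the \emph{heights} of the site \(x\), and write \(V(x)\) for their sum. An edge with endpoints \(x,y\), where \(V(y)=V(x)+1\), is \emph{regular} if
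\[
 q(x,y)=1\qquad\text{and}\qquad q(y,x)=\la,
\]
and \emph{exceptional} otherwise. A \emph{lake} is a profile together with positive rates that have only finitely many exceptional edges. The lake has \emph{level} \(R\), a positive integer, if all heights of endpoints of exceptional edges, and all local minima of \(v\), are at most \(R\). The set \(\{x:x_1=n\}\) is \emph{column \(n\)}.

\subsection{Finitely many particles}

With \(k\) particles the process is an irreducible Markov chain on a countable set. We will use the drift criterion of Meyn and Tweedie \cite[Theorems 4.3 and 6.1]{mt}. Suppose that such a chain has bounded total jump rates and \(LF\le-cF+C\), where \(c>0\) and \(F\ge1\) has finite sublevel sets. Then it has a stationary law \(\mu\) with \(\mu(F)\le C/c\), and its semigroup satisfies, for some \(c',C'>0\),
\begin{equation}
 |P_tf-\mu(f)|\le C'e^{-c't}F\qquad\text{whenever }|f|\le F.\label{eq:mt}
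\end{equation}
In the next two lemmas \(c\) and \(C\) denote positive constants that depend only on \(k\), \(R\), \(\la\) and \(d\).

\begin{lm}\label{lm:tail}
In a lake of level \(R\) the \(k\)-particle process has a stationary law \(\mu_k\). For each of the \(d\) height functions \(h\) and every \(r\),
\begin{align}
 \mu_k\{\text{some particle has }h\ge r\}&\le C\la^{-3r/4},\label{eq:one}\\
 \mu_k\{\text{at least two particles have }h\ge r\}&\le C\la^{-3r/2}.\label{eq:two}
\end{align}
\end{lm}
\begin{proof}
Let \(a=\la^{3/4}-1\), and let \(\ve>0\) be specified below. Put \(a_n=0\) for \(n<R\), and \(a_n=\min(a,\,\ve\la^{(n-R)/(8k)})\) for \(n\ge R\). Define
\[
 \varphi(n)=\prod_{j<n}(1+a_j),\qquad F_h(\eta)=\prod_{x\in\eta}\varphi(h(x)).
\]
Only jumps in the coordinate direction of \(h\) change \(F_h\), and jumps over exceptional edges never do. Consider an edge between heights \(n\) and \(n+1\). If only its lower endpoint is occupied, it contributes \(a_n\) to \(LF_h/F_h\). If only its upper endpoint is occupied, it contributes \(-\la a_n/(1+a_n)\le-\la^{1/4}a_n\).

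Group the particles into maximal runs of consecutive sites in this direction. Each run has two boundary edges. Suppose that one of them leads uphill from a height \(n\ge R+k\). There is no local minimum above \(R\), so the run has heights \(n,n-1,\dots,n-j+1\) for some \(j\le k\), and its other boundary edge leads down to height \(n-j\). The run then contributes at most
\[
 a_n-\la^{1/4}a_{n-j}\le-(\la^{1/8}-1)a_n.
\]
Every other run contributes at most \(2\ve\la^{1/8}\). Choose \(\ve\) so that \(2k\ve\la^{1/8}=(\la^{1/8}-1)a/2\).

If some particle lies above a large enough constant height, then its run contributes at most \(-(\la^{1/8}-1)a\), whether or not it has an uphill boundary edge. In this case \(LF_h\le-cF_h\). Otherwise \(F_h\) and \(LF_h\) are bounded by a constant. Hence \(F=\sum_hF_h\) satisfies \(LF\le-cF+C\). It has finite sublevel sets, so \(\mu_k\) exists and \(\mu_k(F)\le C\). Since \(\varphi(n)\ge\max(1,c\la^{3n/4})\), Markov's inequality gives both bounds.
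\end{proof}

We let \(\mu_0\) be the point mass on the empty configuration. Notice that
\begin{equation}
 \text{if \(\nu\) is stationary and \(\nu\{|\eta|\ge k\}=1\), then \(\nu\) stochastically dominates \(\mu_k\).}\label{eq:dom}
\end{equation}
Indeed, select \(k\) particles of a sample from \(\nu\), run the two configurations in the basic coupling, and let time tend to infinity. In particular \(\mu_k\) is stochastically increasing in \(k\).

\subsection{Emission rates}

Let \(X_1\le\dots\le X_k\) be the first coordinates of the particles, and put
\[
 p_{k,m}(n)=\la^{v(n)}\mu_k\{X_m=n\}.
\]
This quantity is almost constant high above the bottom of the lake.

\begin{lm}\label{lm:cons}
Suppose that \(v\ge r>R\) on \([n_1,n_2]\). Then
\[
 |p_{k,m}(n_1)-p_{k,m}(n_2)|\le C\la^{-r/2}.
\]
For \(k=1\) the difference is zero.
\end{lm}
\begin{proof}
Take adjacent columns \(n,n'\) in the interval, with \(v(n')=v(n)+1\). Let \(U(\eta)\) be the rate at which \(X_m\) moves from \(n\) to \(n'\), and \(W(\eta)\) the rate at which it moves from \(n'\) to \(n\). As \(X_m\) makes unit steps, stationarity gives \(\mu_k(U)=\mu_k(W)\). Thus
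\begin{equation}
\begin{gathered}
 p_{k,m}(n')-p_{k,m}(n)=\mu_k(f_n),\qquad\text{where}\\
 f_n=\la^{v(n)}\bigl(\la{\bf1}\{X_m=n'\}-W-{\bf1}\{X_m=n\}+U\bigr).
\end{gathered}\label{eq:fn}
\end{equation}
All edges between the two columns are regular. Therefore \(|f_n|\le C\la^{v(n)}\), and \(f_n\) vanishes unless the two columns together hold at least two particles. By \eqref{eq:two}, \(|\mu_k(f_n)|\le C\la^{-v(n)/2}\). The profile has no local minimum in the interval, so it takes each value at most twice there. Summing finishes the proof.
\end{proof}

We can now define the \emph{emission rates} of the lake to the right and to the left:
\[
 g^+(k)=\lim_{n\to+\infty}p_{k,k}(n),\qquad g^-(k)=\lim_{n\to-\infty}p_{k,1}(n),\qquad g^\pm(0)=0.
\]
By \eqref{eq:two} these are also the limits of \(\la^{v(n)}\mu_k\{\text{column \(n\) is not empty}\}\). This event is increasing, so \eqref{eq:dom} and the case \(k=1\) of the lemma give
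\begin{equation}
 0<g^\pm(1)\le g^\pm(2)\le\dots\label{eq:gmon}
\end{equation}
\emph{Raising} a lake by \(j\in\Zb\), that is, replacing \(v\) by \(v+j\), leaves the process unchanged and multiplies \(g^\pm\) by \(\la^j\).

\subsection{Filling a lake}

The exceptional rates may keep currents circulating at the bottom of a lake. We show that they cannot stop it from filling up.

\begin{pr}\label{pr:fill}
In every lake, \(\mu_k\) converges weakly to the point mass on the full configuration as \(k\to\infty\).
\end{pr}
\begin{proof}
Let \(\mu\) be the increasing limit of the \(\mu_k\). It is stationary and carried by infinite configurations. By \eqref{eq:dom}, every measure with these two properties dominates \(\mu\). Put \(\kappa=\la^{-1/2}\).

\emph{Step 1: approximate detailed balance.} We claim that there are numbers \(\ve_{xy}\ge0\), with a finite sum over all regular edges, such that
\begin{equation}
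 \mu\{H,\,\eta(x)=0,\,\eta(y)=1\}\le\kappa\,\mu\{H,\,\eta(x)=1,\,\eta(y)=0\}+\ve_{xy}.\label{eq:db}
\end{equation}
Here \(x\) is the lower and \(y\) the upper endpoint of a regular edge, and \(H\) is any event that does not depend on \(\eta(x)\) and \(\eta(y)\).

Fix \(k\), let \(\pi(\eta)=\prod_{x\in\eta}\la^{-V(x)}\) and \(f=\mu_k/\pi\), and let \(u\) be \(\sqrt f\) truncated to \([1/N,N]\). Then
\[
 0=\mu_k(L\log u)\le\mu_k(Lu/u).
\]
Use primes for values at \(\eta'=\eta^{xy}\). An uphill jump \(\eta\to\eta'\) over a regular edge and its reverse together contribute
\[
 -\pi(\eta)\,(u'-u)\,(f'/u'-f/u)
\]
to the right-hand side. This is non-positive, as \(u\) and \(f/u\) are non-decreasing functions of \(f\). A jump over an exceptional edge contributes at most
\[
 q(x,y)\,\mu_k(\eta)\sqrt{f'/f}\le q(x,y)\sqrt{\la\,\mu_k(\eta)\mu_k(\eta')},
\]
which sums over \(\eta\) to at most \(q(x,y)\sqrt\la\). Let \(N\to\infty\). By Fatou's lemma, the sum over regular edges of
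\[
 I^k_{xy}=\sum_{\eta\,:\,x\in\eta,\ y\notin\eta}\Bigl(\sqrt{\mu_k(\eta)}-\sqrt{\la\mu_k(\eta^{xy})}\Bigr)^2
\]
is bounded uniformly in \(k\). The triangle inequality in \(\ell^2\) gives
\[
 \sqrt{\la\,\mu_k\{H,\,\eta(x)=0,\,\eta(y)=1\}}\le\sqrt{\mu_k\{H,\,\eta(x)=1,\,\eta(y)=0\}}+\sqrt{I^k_{xy}}.
\]
Since \((a+b)^2\le\sqrt\la\,a^2+C_\la b^2\), this is \eqref{eq:db} for \(\mu_k\), with error \(C_\la I^k_{xy}\). Pass to a subsequence along which every \(I^k_{xy}\) converges. We obtain \eqref{eq:db} for local \(H\), with summable errors by Fatou's lemma, and then for all \(H\) by approximation.

\emph{Step 2: limits along rays.} A \emph{ray} is a sequence \(z_j=z_0+je\), \(j\ge0\), where \(e\) is one of the \(2d\) unit vectors. It is \emph{good} if all its edges are regular and lead uphill. Every ray has a good tail. Along a finite piece of a ray, the numbers of patterns \(10\) and \(01\) differ by at most one. Summing \eqref{eq:db} with trivial \(H\) thus shows that the expected number of these patterns on a good ray is finite. Hence \(\eta\) has \(\mu\)-a.s.\ a limit along every ray.

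Run the stationary process up to a time \(t>0\). Let \(\ell\) be a ray, and let \(\ell'\) be \(\ell\) or an adjacent ray of the same direction. If \(\eta_0\) has limit \(b\) along \(\ell\), then a.s.\ \(\eta_t=b\) at infinitely many sites of \(\ell'\). For \(\ell'=\ell\), this is because infinitely many sites see no clock ring. Otherwise take adjacent sites \(z\in\ell\), \(z'\in\ell'\) with \(\eta_0(z)=b\). We have \(\eta_t(z')=b\) if the only ring involving these sites is from \(z\) to \(z'\) (when \(b=1\)) or from \(z'\) to \(z\) (when \(b=0\)). These events have probabilities bounded below, and are independent for well separated \(z\), so infinitely many of them occur.

It follows that \(\eta_t\) has limit \(b\) along \(\ell'\). So the limit is a.s.\ conserved in time, and depends only on the direction \(e\) of the ray. Call it \(b_e\). It is deterministic. Otherwise \(\mu(\,\cdot\,|\,b_e=0)\) would be stationary and would dominate \(\mu\), although its density tends to zero along the ray while that of \(\mu\) tends to \(\mu\{b_e=1\}>0\).

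\emph{Step 3: some \(b_e\) equals one.} Suppose that all \(b_e\) vanish. We prove by induction on \(i\) that every translate \(\Pi\) of \(\Zb^i\times\{0\}^{d-i}\) a.s.\ holds finitely many particles. This is clear for \(i=1\), and is a contradiction for \(i=d\).

Let \(i\ge2\). Each slice \(\Pi\cap\{x_i=n\}\) holds finitely many particles by the induction hypothesis. From each site \(x\) of the slice \(P=\Pi\cap\{x_i=R\}\) starts a good ray \((z_j)\) in direction \(e_i\). Fix a finite \(B\subset P\). For \(x\in P\setminus B\), let \(H_x\) be the event that \(P\setminus(B\cup\{x\})\) is empty, and put
\[
 \alpha_j(x)=\mu\{H_x,\ \text{the first particle on the ray from \(x\) is at }z_j\}.
\]
By \eqref{eq:db}, \(\alpha_{j+1}(x)\le\kappa\alpha_j(x)+\ve_{z_jz_{j+1}}\). Also \(\sum_x\alpha_0(x)\le1\), since these events are disjoint. Hence \(\sum_{x,j}\alpha_j(x)<\infty\). The event \(\{\eta\cap P\subset B\}\) is contained in every \(H_x\), so on this event a.s.\ only finitely many of the rays are non-empty. Each ray holds finitely many particles. Letting \(B\) increase to \(P\) shows that \(\eta\cap\Pi\cap\{x_i\ge R\}\) is a.s.\ finite. The same applies to \(\{x_i\le-R\}\), and the induction is complete.

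\emph{Step 4: there are no holes.} Take \(e\) with \(b_e=1\), and let \(P_n=\{x:x\cdot e=n\}\). For large \(n\), all rays from \(P_n\) in direction \(e\) are good. Let \(\beta_j\) be the probability that \(z_j\) is the last hole on such a ray. By \eqref{eq:db}, \(\beta_j\le\kappa\beta_{j+1}+\ve_{z_jz_{j+1}}\), and therefore
\[
 \mu\{\eta(z_0)=0\}\le\sum_j\beta_j\le\frac1{1-\kappa}\sum_j\ve_{z_jz_{j+1}}.
\]
Thus the expected number \(N_n\) of holes in \(P_n\) is finite for large \(n\), and tends to zero.

Let \(A_n\) and \(B_n\) be the expected numbers of \(x\in P_n\) for which \((\eta(x),\eta(x+e))\) is \((0,1)\) and \((1,0)\), respectively. Sum \(\mu(L\eta(x))=0\) over \(x\in P_n\); all terms are absolutely summable. The result says that \(\la A_n-B_n\) does not depend on \(n\), for large \(n\). It tends to zero, so it vanishes, and
\[
 N_{n+1}-N_n=B_n-A_n=(\la-1)A_n\ge0.
\]
Hence \(N_n=0\) for large \(n\). Finally, if a site \(x\) is a.s.\ occupied, then \(\mu(L\eta(x))=0\) shows that so are its neighbours. Therefore all sites are.
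\end{proof}

\section{Lakes in series}

\subsection{The series law}

Take two lakes, and mark the quantities of the second by a tilde. Translate the second by \(De_1\). For large \(D\) of the right parity, the final slope of \(v\) meets the initial slope of \(\tilde v(\,\cdot-D)\) in a column \(n_D\). Use the profile and rates of the first lake up to this column, and those of the translated second lake from this column on. The result is again a lake, the \emph{series connection at distance \(D\)}. Its level can be taken independent of \(D\). We write \(\mu^D_k\), \(p^D_{k,m}\) and \(g_D^+\) for its quantities.

\begin{pr}\label{pr:series}
Fix \(k\), and let \(w_k\) be the probability distribution on \(\{0,\dots,k\}\) determined by
\begin{equation}
 w_k(m)\,g^+(m)=w_k(m-1)\,\tilde g^-(k-m+1),\qquad1\le m\le k.\label{eq:bal}
\end{equation}
Then, as \(D\to\infty\),
\[
 \mu^D_k\to\sum_mw_k(m)\,\mu_m\ \text{ weakly},\qquad g^+_D(k)\to\sum_mw_k(m)\,\tilde g^+(k-m).
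\]
\end{pr}
\begin{proof}
Split a configuration into its part \(\xi\) in the columns up to \(n_D\), and the rest \(\tilde\xi\), translated back by \(De_1\). By \eqref{eq:one}, the laws of \((\xi,\tilde\xi)\) are tight on the countable set of pairs with \(|\xi|+|\tilde\xi|=k\). Consider a convergent subsequence. Testing against finitely supported functions shows that the limit is stationary for the two lakes running independently. It is therefore of the form \(\sum_mw(m)\,\mu_m\otimes\tilde\mu_{k-m}\).

To identify \(w\), fix a large \(r\). Let \(n\) be the column of height \(r\) on the final slope of \(v\), and \(\tilde n\) the one on the initial slope of \(\tilde v\). By Lemma \ref{lm:cons},
\[
 |p^D_{k,m}(n)-p^D_{k,m}(D+\tilde n)|\le C\la^{-r/2},
\]
uniformly in large \(D\). If \(X_m=n\), then either \(|\xi|=m\), or two particles are in columns of height at least \(r\). If \(X_m=D+\tilde n\), then either \(|\xi|=m-1\), or the same alternative occurs. Using \eqref{eq:two} and letting \(D\to\infty\), we get
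\[
 |w(m)\,p_{m,m}(n)-w(m-1)\,\tilde p_{k-m+1,1}(\tilde n)|\le C\la^{-r/2}.
\]
Now \(r\to\infty\) gives \eqref{eq:bal}. Thus \(w=w_k\), and the first limit follows.

For the second, let \(n'\) be the column of height \(r\) on the final slope of \(\tilde v\). By Lemma \ref{lm:cons}, \(g^+_D(k)\) is within \(C\la^{-r/2}\) of \(p^D_{k,k}(D+n')\). The latter tends to \(\sum_{m<k}w_k(m)\,\tilde p_{k-m,k-m}(n')\). Again let \(r\to\infty\).
\end{proof}

\subsection{A pump}

We call a lake a \emph{pump} if
\[
 \theta:=\frac{g^+(2)/g^-(2)}{g^+(1)/g^-(1)}<1.
\]
In words, a second particle shifts the emission towards the left. The existence of a pump is the step that needs non-reversibility.

\begin{pr}\label{pr:pump}
There is a pump with all rates in \([1,\la]\).
\end{pr}
\begin{proof}
Take \(v(n)=|n|\), and change only the rates out of the origin. For \(s>0\), set
\[
 q(0,e_1)=s\sqrt\la,\qquad q(0,y)=s\quad\text{for the other neighbours }y.
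\]
These lakes have level one, and we mark their quantities by \(s\). Reflection in column \(0\) turns \(\theta\) into \(1/\theta\). It is therefore enough to find \(s\in[1,\sqrt\la]\) with \(\theta(s)\ne1\). We do so by showing that \(\theta(s)\) is real analytic on \((0,\infty)\) and does not tend to one as \(s\to0\).

For one particle, let \(\alpha\) be the stationary mass of the origin, and \(\beta\) that of the rest of column \(0\). Balancing the jumps between this column and its two neighbours gives
\[
 g_s^+(1)=\beta+s\alpha\sqrt\la,\qquad g_s^-(1)=\beta+s\alpha.
\]
Changing \(s\) only rescales the holding time at the origin, so \(s\alpha/\beta\) is constant. Hence \(g_s^+(1)/g_s^-(1)\) is a constant larger than one.

For two particles, the laws \(\mu^s_2\) are tight by \eqref{eq:one}. Any limit as \(s\to0\) is stationary for the rates with \(s=0\). Under these rates one particle ends up frozen at the origin. The other then moves on the connected set \(\Zb^d\setminus\{0\}\), with stationary law proportional to \(\la^{-V}\). In the limit, \(p_{2,2}(n)\) and \(p_{2,1}(-n)\) are therefore equal to the same positive constant for all \(n\ge1\). Lemma \ref{lm:cons} is uniform in \(s\), so both \(g^+_s(2)\) and \(g^-_s(2)\) tend to this constant. Thus \(\lim_{s\to0}\theta(s)<1\).

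It remains to prove that \(g^\pm_s(2)\) are analytic. Take \(F\) from the proof of Lemma \ref{lm:tail}; it does not depend on \(s\). Let \(\mathcal B\) be the Banach space of functions of two-particle configurations with norm \(\sup|f|/F\). Fix \(s_0>0\) and write \(L_s=L_{s_0}+(s-s_0)M\). A jump changes \(F\) by a bounded factor, so these operators are bounded on \(\mathcal B\). By \eqref{eq:mt}, so is
\[
 Kf=\int_0^\infty\bigl(P^{s_0}_tf-\mu_2^{s_0}(f)\bigr)\,dt,
\]
and \(L_{s_0}Kf=\mu^{s_0}_2(f)-f\). From \(\mu_2^s(L_sKf)=0\) we get, for \(s\) near \(s_0\),
\[
 \mu^s_2=\mu^{s_0}_2\bigl(I-(s-s_0)MK\bigr)^{-1}
\]
as functionals on \(\mathcal B\). So \(\mu_2^s(f)\) is analytic in \(s\) for each \(f\in\mathcal B\). By \eqref{eq:fn} with \(k=m=2\),
\[
 g^+_s(2)=\mu_2^s\Bigl(\la^2{\bf1}\{X_2=2\}+\sum_{n\ge2}f_n\Bigr).
\]
The function in parentheses does not depend on \(s\). It belongs to \(\mathcal B\), since \(|f_n|\le C\la^n\) and \(F\ge c\la^{3n/2}\) wherever \(f_n\ne0\). The same argument applies to \(g^-_s(2)\).
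\end{proof}

\subsection{A long line of pumps}

Fix a pump as in Proposition \ref{pr:pump}, with its parameter \(\theta\in(0,1)\). Fix also an arbitrary lake, with stationary laws \(\mu_k\) and emission rates \(g^+(k)\). We attach many pumps to it, each raised so high that it rarely holds a particle. Their joint effect is described by the equations
\begin{equation}
 \dot g_k=g_k\,(\theta g_{k-1}-g_k),\qquad g_k(0)=g^+(k)\quad(k\ge1),\qquad g_0\equiv0.\label{eq:ode}
\end{equation}
Solved successively, these are logistic equations, so they have positive solutions for all \(t\ge0\). Let \(Y_t\) be the pure death chain which runs \emph{backwards} in time from \(Y_T=k\), and jumps from \(j\) to \(j-1\) at rate \(g_j(t)\). Write \(Q_T(k,\cdot)\) for the law of \(Y_0\).

\begin{pr}\label{pr:line}
Let \(\Lambda\subset\Zb^d\) be finite, \(T,\delta>0\) and \(M\ge1\). By connecting finitely many raised copies of the pump to the right of the given lake, at distances as large as we please, we can obtain a lake whose stationary laws \(\mu^*_k\) satisfy
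\[
 \Bigl|\mu^*_k(H)-\sum_mQ_T(k,m)\,\mu_m(H)\Bigr|\le\delta
\]
for all \(k\le M\) and all events \(H\) that depend only on \(\Lambda\).
\end{pr}
\begin{proof}
Suppose that the lake built so far has right emission rates \(\sigma g_k\), where \(\sigma>0\) is a normalising factor, initially one. Let \(\nu_k\) be the restrictions of its stationary laws to \(\Lambda\). Let \(\tilde g^\pm\) be the emission rates of the pump. Connect the pump, raised by \(j\), and put \(\ve=\sigma\la^{-j}/\tilde g^-(1)\). By \eqref{eq:bal}, the limiting probabilities that the pump holds \(0\), \(1\), \(2\), or more of \(k\) particles are proportional to
\[
 1,\qquad\ve g_k,\qquad\ve^2\,\frac{\tilde g^-(1)}{\tilde g^-(2)}\,g_kg_{k-1},\qquad O(\ve^3).
\]
Take \(\sigma\tilde g^+(1)/\tilde g^-(1)\) as the new normalising factor. By Proposition \ref{pr:series}, the new quantities are, in the limit \(D\to\infty\),
\begin{equation}
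\begin{aligned}
 g_k^{\text{new}}&=g_k+\ve g_k\,(\theta g_{k-1}-g_k)+O(\ve^2),\\
 \nu_k^{\text{new}}&=\nu_k+\ve g_k\,(\nu_{k-1}-\nu_k)+O(\ve^2)
\end{aligned}\label{eq:euler}
\end{equation}
for \(1\le k\le M\). The errors are uniform for \((g_1,\dots,g_M)\) in compact subsets of \((0,\infty)^M\).

Given a small \(\tau>0\), at each step we choose \(j\) so that \(\tau/\la\le\ve\le\tau\). We then choose \(D\) so large that \eqref{eq:euler} holds with an additional error of at most \(\ve^2\). We stop when the sum of the \(\ve\)'s first reaches \(T\). This is an Euler scheme for the finite system that consists of \eqref{eq:ode} and \(\dot\nu_k=g_k(\nu_{k-1}-\nu_k)\), \(1\le k\le M\). As \(\tau\to0\), it converges to the solution at time \(T\). By Kolmogorov's equation for \(Y\), that solution is \(\nu_k(T)=\sum_mQ_T(k,m)\nu_m(0)\).
\end{proof}

The next lemma is where \(\theta<1\) is used. The rates \(g_k(t)\) become almost independent of \(k\), so the pumps take an almost Poisson number of particles, with a large mean, regardless of how many are left.

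\begin{lm}\label{lm:death}
For every \(M_0\ge1\),
\begin{itemize}
 \item[(a)] \(\lim_{k\to\infty}Q_T(k,[0,M_0])=0\) for each \(T>0\);
 \item[(b)] \(\lim_{T\to\infty}\sup_kQ_T(k,[1,M_0])=0\).
\end{itemize}
\end{lm}
\begin{proof}
By \eqref{eq:gmon}, comparison of consecutive equations in \eqref{eq:ode} shows inductively that \(g_{k-1}(t)\le g_k(t)\). Hence \(\dot g_k\le-(1-\theta)g_k^2\). With \(y=1/(1-\theta)\) we obtain, for \(k\ge1\),
\begin{equation}
 \frac1{t+1/g_1(0)}=g_1(t)\le g_k(t)\le\min\bigl(g_k(0),\,y/t\bigr).\label{eq:gb}
\end{equation}

For (a), take \(0<t_1<T\). On \([t_1,T]\) all rates are at most \(y/t_1\), so \(\Pv\{Y_{t_1}\le M_0\}\to0\) as \(k\to\infty\). A jump from \(M_0+1\) to \(M_0\) during \([0,t_1]\) has probability at most \(t_1g_{M_0+1}(0)\). Now let \(t_1\to0\).

By (a) at time one and the Markov property, (b) follows if we show that, for each \(M_1\),
\[
 \Pv\{1\le Y_1\le M_1\}\to0\quad\text{as }T\to\infty,\quad\text{uniformly in }Y_T.
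\]
Put \(Z_s=Y_{e^s}\) for \(0\le s\le\log T\). This chain has rates \(y_k(s)=e^sg_k(e^s)\). By \eqref{eq:gb}, these lie in \([c,y]\) for \(k\ge1\), where \(c=g_1(1)\). The deficits \(d_k=y-y_k\) satisfy
\[
 d_k'=-y_k\,(d_k-\theta d_{k-1}),\qquad d_0\equiv y.
\]
We claim that
\begin{equation}
 0\le d_k(s)\le\bar d_k(s):=y\,\bigl(\theta^k+e^{-c(1-\theta)s}\bigr).\label{eq:def}
\end{equation}
This is clear for \(k=0\) and for \(s=0\). It then follows by induction on \(k\), since
\[
 \bar d_k'+y_k(\bar d_k-\theta\bar d_{k-1})=(y_k-c)\,e^{-c(1-\theta)s}\ge0.
\]

Let \(H\) be the event that \(Z_n\ge cn/2\) for all integers \(n\in[n_0,\log T]\). If \(Z_n<cn/2\) and \(Z_0\ge1\), then the chain made fewer than \(cn/2\) jumps in a time \(n\) during which its rate was at least \(c\). This has exponentially small probability in \(n\). Thus \(\Pv\{Z_0\ge1,\,H^c\}\) tends to zero as \(n_0\to\infty\), uniformly in \(T\) and the starting point.

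Compare \(Z\) with the chain that has the same starting point and jumps down at the constant rate \(y\). On paths with \(Z_0\ge1\), the density of the first law with respect to the second is a product of factors \(y_k(s)/y\le1\), one for each jump, times
\[
 \exp\Bigl(\int_0^{\log T}d_{Z_s}(s)\,ds\Bigr).
\]
As \(Z_s\) is non-decreasing in \(s\), \eqref{eq:def} bounds this on \(H\) by a constant \(C(n_0)\), which depends on neither \(T\) nor the starting point. Consequently
\[
 \Pv\{1\le Z_0\le M_1,\,H\}\le C(n_0)\,M_1\max_j\Pv\{\text{Poisson}(y\log T)=j\}.
\]
Let \(T\to\infty\), and then \(n_0\to\infty\).
\end{proof}

\section{Loss of the stationary measures}

For a finite \(\Lambda\subset\Zb^d\), let \(\mathcal N_\Lambda\) be the event that \(\eta\) is not constant on \(\Lambda\). We first show that, whatever the rates are on a finite set, a small perturbation elsewhere can make this event unlikely under all stationary measures at once.

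\begin{pr}\label{pr:ext}
Let \(\la>1\), \(\delta>0\), and let \(\Lambda\) be finite. Any positive rates on a finite subset of \(\vec E\) can be extended, with values in \([1,\la]\) on the rest of \(\vec E\), so that every stationary measure \(\nu\) satisfies \(\nu(\mathcal N_\Lambda)\le3\delta\).
\end{pr}
\begin{proof}
Start from the lake with profile \(|n|\) that has the prescribed rates, and the values of a regular edge everywhere else. By Proposition \ref{pr:fill} there is an \(M_0\) with \(\mu_m\{\Lambda\not\subset\eta\}\le\delta\) for all \(m>M_0\). By Lemma \ref{lm:death} we can choose first \(T\), and then \(M\), so that
\[
 \sup_kQ_T(k,[1,M_0])\le\delta\qquad\text{and}\qquad Q_T(M,[0,M_0])\le\delta.
\]
Apply Proposition \ref{pr:line}, with distances so large that the prescribed rates are untouched. The new lake has all its other rates in \([1,\la]\). Since \(\mu_0(\mathcal N_\Lambda)=0\), it satisfies
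\[
 \mu^*_k(\mathcal N_\Lambda)\le3\delta\quad(k\le M),\qquad\mu^*_M\{\Lambda\not\subset\eta\}\le3\delta.
\]
The number of particles is conserved. Any stationary measure is therefore a mixture of \(\mu^*_0,\dots,\mu^*_{M-1}\) and of a stationary measure with at least \(M\) particles, possibly infinitely many. By \eqref{eq:dom} the latter dominates \(\mu^*_M\), so it too gives \(\mathcal N_\Lambda\) probability at most \(3\delta\).
\end{proof}

\begin{tm}\label{tm:main}
Let \(d\ge2\) and \(\la>1\). Let \(\mathcal T\) be the set of nearest neighbour rates \(q\in[1,\la]^{\vec E}\) on \(\Zb^d\) for which every stationary measure of the exclusion process is a mixture of the point masses on the empty and the full configuration.
\begin{itemize}
 \item[(a)] \(\mathcal T\) is a dense \(G_\delta\) set in the product topology.
 \item[(b)] \(\mathcal T\) contains rates with \(q(x,y)\to1\) as \(|x|\to\infty\).
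\end{itemize}
\end{tm}
\begin{proof}
Let \(\Lambda_n=\{-n,\dots,n\}^d\). Let \(\mathcal U_n\) be the set of \(q\in[1,\la]^{\vec E}\) all of whose stationary measures satisfy \(\nu(\mathcal N_{\Lambda_n})<1/n\). Then \(\mathcal T=\bigcap_n\mathcal U_n\).

For local \(f\), the quantity \(\nu(Lf)\) is jointly continuous in \((q,\nu)\). So the pairs \((q,\nu)\) with \(\nu\) stationary for \(q\) and \(\nu(\mathcal N_{\Lambda_n})\ge1/n\) form a compact set. Its projection is the complement of \(\mathcal U_n\), hence \(\mathcal U_n\) is open. It is dense by Proposition \ref{pr:ext}, and (a) follows from Baire's theorem.

For (b), take \(\la_n\in(1,\la]\) decreasing to one, and \(E_0=\emptyset\). Suppose that rates have been fixed on a finite set \(E_{n-1}\subset\vec E\). Proposition \ref{pr:ext}, used with \(\la_n\), extends them to some \(q_n\in\mathcal U_n\) with all other values in \([1,\la_n]\). As \(\mathcal U_n\) is open, there is a finite \(E_n\supset E_{n-1}\), containing all edges of \(\Lambda_n\), such that every \(q\in[1,\la]^{\vec E}\) equal to \(q_n\) on \(E_n\) lies in \(\mathcal U_n\). Fix the rates on \(E_n\) to be those of \(q_n\). The resulting rates belong to every \(\mathcal U_n\), and lie in \([1,\la_n]\) outside \(E_{n-1}\).
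\end{proof}

\begin{rem}
The process is often specified by a stochastic matrix \(p\). Put \(p(x,y)=q(x,y)/(2d\la)\) for neighbours, and assign the remaining mass to \(p(x,x)\). This only rescales time, so the theorem gives irreducible stochastic matrices that are uniformly as close as we like to that of simple random walk. The condition \(d\ge2\) is necessary, since nearest neighbour rates on \(\Zb\) always have non-trivial reversible measures \cite{cl}.
\end{rem}

\begin{cor}
If \(q\in\mathcal T\), then for all \(x,y\in\Zb^d\),
\[
 \lim_{T\to\infty}\ \sup_\eta\ \frac1T\int_0^T\Pv_\eta\{\eta_t(x)\ne\eta_t(y)\}\,dt=0.
\]
\end{cor}
\begin{proof}
Take any \(T_n\to\infty\) and any sequence of initial configurations. Every weak limit point \(\nu\) of the laws averaged over \([0,T_n]\) satisfies \(\nu(Lf)=0\) for local \(f\). It is therefore trivial, and \(\nu\{\eta(x)\ne\eta(y)\}=0\).
\end{proof}

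\section{Non-amenable graphs}\label{sc:nonam}

Lakes exist on \(\Zb^d\) because an arbitrarily weak drift can confine a particle there. We close with a class of graphs where this is impossible, and where the conclusion is reversed. Let \(G\) again be any infinite connected graph of bounded degree. Let \(A\) be its adjacency matrix, \(\Delta\) the diagonal matrix of degrees, and
\[
 \varrho=\|\Delta^{-1/2}A\Delta^{-1/2}\|_{\ell^2\to\ell^2}
\]
the spectral radius of simple random walk. The graph is non-amenable if \(\varrho<1\).

\begin{tm}\label{tm:nonam}
Let \(1<\la<1/\varrho\) and \(q\in[1,\la]^{\vec E}\). For every vertex \(o\) and every \(\alpha\in(0,1)\) there is a stationary measure \(\nu\) with \(\nu\{\eta(o)=1\}=\alpha\) and
\[
 \sup_x\sum_y\Cov_\nu\bigl(\eta(x),\eta(y)\bigr)^2<\infty.
\]
In particular \(\nu\) is not trivial.
\end{tm}
\begin{proof}
The matrix \(K_t=\exp(t(\la A-\Delta))\) is symmetric and has non-negative entries. As quadratic forms, \(\la A-\Delta\le-(1-\la\varrho)\Delta\). Hence \(\|K_t\|\le e^{-(1-\la\varrho)t}\).

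Take a finite set \(B\ni o\), and run the exclusion process on the edges inside \(B\). In addition, let each edge from a site \(z\in B\) to the complement of \(B\) ring at rate one, and reset \(\eta(z)\) to an independent Bernoulli(\(\beta\)) value. For each \(\beta\in[0,1]\), one of the two constant configurations can be reached from every state. The stationary law \(\nu_B\) is therefore unique, and continuous in \(\beta\). Its density at \(o\) is \(0\) for \(\beta=0\) and \(1\) for \(\beta=1\). Choose \(\beta\) so that it equals \(\alpha\).

Run two copies that initially differ only at \(z\), with the same clocks and resets. They always differ in at most one site. This discrepancy moves from \(x\) to a neighbour \(y\in B\) at rate \(q(x,y)\) or \(q(y,x)\), according to the state of \(y\). It disappears at rate one for each edge from \(x\) that leaves \(B\). The probability \(m_t(x)\) that it is at \(x\) thus satisfies \(\dot m_t\le(\la A-\Delta)m_t\), whence \(m_t(x)\le K_t(z,x)\). In other words, changing the initial state at \(z\) changes
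\[
 f^x_t(\eta):=\Pv_\eta\{\eta_t(x)=1\}
\]
by at most \(K_t(z,x)\).

Let \(c(\eta,\eta')\) be the transition rates of this finite chain. Differentiating \(\nu_B(f^x_tf^y_t)\) in \(t\) and using stationarity gives
\begin{multline*}
 \Cov_{\nu_B}\bigl(\eta(x),\eta(y)\bigr)\\
 =\int_0^\infty\sum_{\eta,\eta'}\nu_B(\eta)\,c(\eta,\eta')\bigl(f^x_t(\eta')-f^x_t(\eta)\bigr)\bigl(f^y_t(\eta')-f^y_t(\eta)\bigr)\,dt.
\end{multline*}
Each edge causes transitions at rate at most \(\la\), and these affect only its endpoints. The absolute value of the covariance is therefore at most
\begin{multline*}
 \la\int_0^\infty\sum_{\{z,z'\}\in E}\bigl(K_t(z,x)+K_t(z',x)\bigr)\bigl(K_t(z,y)+K_t(z',y)\bigr)\,dt\\
 =\la\int_0^\infty\bigl(K_t(\Delta+A)K_t\bigr)(x,y)\,dt.
\end{multline*}
This is an entry of a bounded symmetric operator on \(\ell^2(S)\) that does not depend on \(B\). Its rows are bounded in \(\ell^2\).

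Let \(\nu\) be a weak limit point of \(\nu_B\) as \(B\) increases to \(S\). It satisfies \(\nu(Lf)=0\) for local \(f\), has density \(\alpha\) at \(o\), and inherits the covariance bound. A trivial measure with this density would have all covariances equal to \(\alpha(1-\alpha)\).
\end{proof}

Theorems \ref{tm:main} and \ref{tm:nonam} do not cover the other amenable transitive graphs. We do not know whether the dividing line between stability and instability is amenability or subexponential growth.

\end{document}
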